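\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\fo}{f_{\mathrm{opt}}}

\begin{document}
\title[The vector-valued Borell inequality]{The vector-valued Borell inequality: All Dimensions and All Negative Correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the vector-valued Borell inequality conjectured by Hwang, Neeman, Parekh, Thompson and Wright. For all $2\leq k\leq N$ and every correlation in $(-1,0)$, the Gaussian noise stability of a map from $\R^N$ into the unit ball of $\R^k$ is minimized by $(x_1,\dots,x_k)/|(x_1,\dots,x_k)|$, and the minimizer is unique up to orthogonal transformations. The proof combines a topological localization principle with a spherical harmonics decomposition in which each mode is lifted to a radial function in a higher dimension. As consequences, we obtain the exact integrality gap $0.498\ldots$ of the basic semidefinite relaxation of Quantum Max-Cut and the sharp Unique Games hardness of rank-two Max-Cut. We also show that the companion conjecture, for positive correlations and maps of mean zero, fails when $k=2$.
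\end{abstract}
\maketitle

\section{Introduction}

In 1985, Borell \cite{Bor85} proved that half-spaces have the largest noise stability among all sets of a given Gaussian measure. His theorem contains the Gaussian isoperimetric inequality as a limiting case. It is also the analytic input of the Majority is Stablest theorem \cite{MOO10}, and hence of the sharp Unique Games hardness of Max-Cut \cite{KKMO07}. Its equality cases and its quantitative forms were obtained in \cite{Eld15, MN15}.

This article concerns the extension of Borell's theorem to vector-valued maps. Let $\gamma_N$ be the standard Gaussian measure on $\R^N$. We write $\langle\cdot,\cdot\rangle$ and $\Vert\cdot\Vert$ for the scalar product and the norm of $L^2(\gamma_N)$, and $\Pi_d$ for the projection onto the Hermite polynomials of degree $d$. For $-1<\rho<1$ and $f\in L^2(\gamma_N;\R^k)$, set
\[
T_\rho f(x):=\int_{\R^N}f\big(\rho x+\sqrt{1-\rho^2}\,y\big)\,d\gamma_N(y),\qquad
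\Stab_\rho(f):=\langle f,T_\rho f\rangle=\sum_{d=0}^\infty\rho^d\Vert\Pi_df\Vert^2 .
\]
Let $\B^k$ be the closed unit ball of $\R^k$. All maps below are assumed to be measurable. For $k\leq N$, let
\[
\fo(x):=\frac{(x_1,\dots,x_k)}{|(x_1,\dots,x_k)|},\qquad F_k(\rho):=\Stab_\rho(\fo),
\]
and
\[
E_{N,k}:=\left\{\frac{Ux}{|Ux|}:\ U\in\R^{k\times N},\ UU^T=I_k\right\}.
\]
Since $\fo$ is odd, $F_k(-\rho)=-F_k(\rho)$. From now on $\rho\in(0,1)$, and a negative correlation is written as $-\rho$.

In their work on Quantum Max-Cut, Hwang, Neeman, Parekh, Thompson and Wright \cite{HNPTW} conjectured that
\begin{equation}\label{VB}
\Stab_{-\rho}(f)\geq-F_k(\rho)\qquad\text{for all }f:\R^N\rightarrow\Sp^{k-1},\ 0<\rho<1,
\end{equation}
and that the optimizer is unique up to the natural symmetries. They called \eqref{VB} the vector-valued Borell inequality. The case $k=1$ is Borell's theorem, and the endpoints $\rho=0,1$ are trivial. By expanding $f$ in spherical harmonics on each sphere, they proved the following case.

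\begin{theorema}[\cite{HNPTW}]\label{A}
Inequality \eqref{VB} holds when $N=k$.
\end{theorema}

The applications, however, need $k$ fixed and $N$ arbitrary. Adapting a variational argument of Heilman and Tarter \cite{HT21}, the authors of \cite{HNPTW} found a reduction to $N=k$, but only for the companion conjecture
\begin{equation}\label{VBplus}
\Stab_\rho(f)\leq F_k(\rho)\qquad\text{for all }f:\R^N\rightarrow\Sp^{k-1}\text{ with }\int_{\R^N}f\,d\gamma_N=0
\end{equation}
(see also \cite[Conjecture 1.3]{Hei25}). The proof of Theorem \ref{A} does not apply to \eqref{VBplus}. Heilman \cite{Hei25} then established both inequalities for $k=3$ and $\rho<0.104$. Recently, by a numerical estimate of the norm of a matrix in the Laguerre basis, he obtained the following.

\begin{theorema}[\cite{Hei26}]\label{B}
Inequalities \eqref{VB} and \eqref{VBplus} hold for all $N\geq k$ if $k=3$ and $\rho\leq0.5843$, or if $k\geq4$ and $\rho\leq3/5$.
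\end{theorema}

Theorem \ref{B} yields the sharp Unique Games hardness of rank-$k$ Max-Cut for $k\geq3$. It does not cover $k=2$. It also leaves out the strong correlations, such as $\rho\approx0.97$ with $k=3$, on which the integrality gap of Quantum Max-Cut depends.

Our main result settles the conjecture \eqref{VB} in full.

\begin{theorem}\label{T1}
Let $2\leq k\leq N$ and $0<\rho<1$. For all $f:\R^N\rightarrow\B^k$, we have
\[
\Stab_{-\rho}(f)\geq-F_k(\rho).
\]
Equality holds if and only if $f$ agrees a.e. with an element of $E_{N,k}$.
\end{theorem}

Theorem \ref{T1} follows at once from a statement about odd maps.

\begin{theorem}\label{T2}
Let $2\leq k\leq N$ and $0<\rho<1$. For all odd $f:\R^N\rightarrow\B^k$, we have
\[
\Stab_\rho(f)\leq F_k(\rho).
\]
Equality holds if and only if $f$ agrees a.e. with an element of $E_{N,k}$.
\end{theorem}

We now explain the method. The first step is a localization principle (Theorem \ref{Loc}). It shows that, to bound a quadratic functional such as $\Stab_\rho$ on odd maps, it suffices to bound it on the maps $\R^k\rightarrow\B^k$ that are orthogonal to one radial function. We are free to choose this function, and the choice of a constant leads to \eqref{VBplus}. The principle is modeled on Gromov's proof of the Gaussian waist inequality \cite{Gro03}. We derive it from the instability under translations used in \cite{HT21, HNPTW}, a Morse index argument in the spirit of \cite{LS88}, and the Borsuk--Ulam theorem.

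The second step uses the idea by which Do, Lam and Lu \cite{DLL25} obtained the sharp stability of the second order Heisenberg Uncertainty Principle. They replace the deficit by a quadratic form and regard the mode of degree $\ell$ as a radial function in a dimension larger by $2\ell$. On the radial mode, they raise the dimension by two through the substitution $G\mapsto G'/r$. In our problem the quadratic form is $\int\lambda|f|^2d\gamma_k-\Stab_\rho(f)$, where $T_\rho\fo=\lambda\fo$, as in \cite{Hei25, Hei26}. As $\rho\rightarrow1$, this form, divided by $1-\rho$, tends to
\[
\int_{\R^k}\Big(|\nabla f|^2-\frac{k-1}{|x|^2}|f|^2\Big)d\gamma_k .
\]
When $k\geq7$, the Hardy inequality controls the singular term, as in the theorem of J\"ager and Kaul \cite{JK83} on the equator map. When $k\leq6$, the limiting form has infinitely many negative radial directions, and one orthogonality condition cannot remove them.

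The third step resolves this difficulty. We write the noise stability of odd maps as an average of other quadratic forms, each of which has at most one negative radial direction. We then localize each of them separately, with its own orthogonality condition. These forms come from Ewald's splitting \cite{Ewa21} of $1/|x|$ into a short range and a long range part. They lead to the following inequality, which is stronger than the one in Theorem \ref{T2}. Here
\[
I_z(a,b):=\frac{\int_0^zt^{a-1}(1-t)^{b-1}dt}{\int_0^1t^{a-1}(1-t)^{b-1}dt}.
\]

\begin{theorem}\label{T3}
Let $2\leq k\leq6$, $N\geq k$ and $0<z<1$. For all odd $f:\R^N\rightarrow\B^k$, we have
\[
\sum_{j=0}^\infty I_z\Big(j+\frac12,\frac{k+1}2\Big)\Vert\Pi_{2j+1}f\Vert^2\leq I_z\Big(\frac12,\frac k2\Big).
\]
Equality holds for $f\in E_{N,k}$.
\end{theorem}

The proofs are not computer-assisted. The numerical input consists of a few values of the Gaussian distribution function and of elementary functions, in Lemmas \ref{Lh} and \ref{Lconv}.

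Theorem \ref{T1} removes the hypothesis \eqref{VB} from the results of \cite{HNPTW}. We state two consequences that Theorem \ref{B} does not give. Consider a finite graph with a probability distribution on its edges $uv$. Its Quantum Max-Cut value is the largest eigenvalue of $\mathbb{E}_{uv}\frac14(I-X_uX_v-Y_uY_v-Z_uZ_v)$, where $X_u,Y_u,Z_u$ are the Pauli matrices acting on the qubit $u$. The basic semidefinite relaxation is the maximum of $\mathbb{E}_{uv}\frac14(1-3\,\xi_u\cdot\xi_v)$ over unit vectors $\xi_u$ of arbitrary dimension. The integrality gap is the infimum, over all graphs, of the ratio of the first number to the second. Rank-$k$ Max-Cut is the problem of maximizing $\mathbb{E}_{uv}\frac12(1-\xi_u\cdot\xi_v)$ over $\xi_u\in\Sp^{k-1}$.

\begin{theorem}\label{T4}
The integrality gap of the basic semidefinite relaxation of Quantum Max-Cut equals the approximation ratio $0.498\ldots$ of the algorithm of Gharibian and Parekh \cite{GP19}.

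Moreover, for every $\varepsilon>0$, it is Unique Games-hard to approximate rank-two Max-Cut within a factor that exceeds by $\varepsilon$ the ratio of the algorithm of Bri\"et, de Oliveira Filho and Vallentin \cite{BOV10}.
\end{theorem}

Finally, oddness cannot in general be weakened to mean zero in Theorem \ref{T2}. In particular, the full conjecture \eqref{VB} cannot be reached through \eqref{VBplus}.

\begin{theorem}\label{T5}
For $k=2$, inequality \eqref{VBplus} is false for all $\rho$ sufficiently close to $1$.
\end{theorem}

We make no claim about \eqref{VBplus} for $k\geq3$.

Section 2 contains some one-dimensional lemmas, the spherical harmonics decomposition and the localization principle. It ends with the proofs of Theorem \ref{T4} and Theorem \ref{T5}. Theorem \ref{T3}, Theorem \ref{T2} and Theorem \ref{T1} are proved in Section 3.

\section{Preliminaries and a localization principle}

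Throughout the paper, we write
\[
p:=\frac{k-1}2,\qquad r:=|x|,\qquad s:=\frac{r^2}2,\qquad \mu(y):=\sqrt{\frac2\pi}\int_0^ye^{-v^2/2}dv .
\]
A radial function is identified with its profile, so that it can be considered in any dimension.

\subsection{Some one-dimensional lemmas}

\begin{lemma}\label{Lh}
Let $h(y):=ye^{y^2/2}\big(\frac1{\mu(y)}-1\big)$. For all $y>0$,
\[
h(y)\leq\sqrt{\pi/2}\qquad\text{and}\qquad h(y)\leq\tfrac56\max\{1,y^{-1/5}\}.
\]
\end{lemma}

\begin{proof}
Let $M(y)=e^{y^2/2}\int_y^\infty e^{-v^2/2}dv=\int_0^\infty e^{-yv-v^2/2}dv$ be the Mills ratio. It is log-convex, and $yM(y)=\int_0^\infty e^{-v-v^2/(2y^2)}dv$ increases to $1$. We have $M(0)=\sqrt{\pi/2}$ and
\[
M(\tfrac12)<0.8764,\quad M(1)<0.6557,\quad M(2)<0.4214,\quad M(3)<0.3046 .
\]
By Jensen's inequality,
\[
h(y)=\sqrt{\frac2\pi}\,\frac{yM(y)}{\mu(y)}=\frac{M(y)}{\int_0^1e^{-y^2v^2/2}dv}\leq e^{H(y)},\qquad H(y):=\frac{y^2}6+\log M(y).
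\]
Since $\mu(2)>0.95$ and $\mu(3)>0.99$, the first expression gives $h<0.81$ on $[2,3]$ and on $[3,\infty)$. The function $H$ is convex, and
\[
H(0)=\log\sqrt{\pi/2}<0.226,\quad H(\tfrac12)<-0.09,\quad H(1)<-0.25,\quad H(2)<-0.19 .
\]
This proves the first bound. Since $\log\frac56>-0.183$, it also proves the second one on $[1,2]$. Lastly, bounding $H$ by its chords, we get
\begin{align*}
H(y)+\tfrac15\log y&\leq0.226-0.632y+\tfrac15\log y\leq0.026+\tfrac15\log\tfrac{0.2}{0.632}<-0.2&&\text{on }(0,\tfrac12],\\
H(y)+\tfrac15\log y&\leq0.07-0.32y+\tfrac15\log y\leq-0.13+\tfrac15\log\tfrac58<-0.2&&\text{on }[\tfrac12,1].
\end{align*}
This proves the second bound on $(0,1]$.
\end{proof}

The next lemma is a Hardy inequality for radial functions that vanish on a given sphere.

\begin{lemma}\label{LH}
For each $k\geq2$, there exist $r_0>0$ and a function $W$ on $(0,\infty)$ satisfying
\[
yW(y)\geq\begin{cases}
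23/12&\text{if }k=2,\\
8/3&\text{if }k=3,\\
2\sqrt{k-2}\,\max\{1,y^{-1/5}\}&\text{if }4\leq k\leq6,\\
(k-1)/y&\text{if }k\geq7,
\end{cases}
\]
such that, for all $b>0$ and all $G\in C^1(0,\infty)$ with $G(r_0/\sqrt b)=0$,
\begin{equation}\label{Hardy}
\int_0^\infty bW(\sqrt b\,r)\,G^2\,r^{k-1}e^{-br^2/2}dr\leq\int_0^\infty|G'|^2r^{k-1}e^{-br^2/2}dr .
\end{equation}
\end{lemma}

\begin{proof}
By scaling, we may take $b=1$. Let $\omega=r^{k-1}e^{-r^2/2}$ and
\[
\mathcal N\varphi:=-\frac{(\omega\varphi')'}\omega=-\varphi''+\Big(r-\frac{k-1}r\Big)\varphi' .
\]
Suppose that $\varphi'>0$, $\varphi(r_0)=0$ and $\mathcal N\varphi=W\varphi$ with $W\geq0$. For $r\neq r_0$,
\[
\Big(\omega\frac{\varphi'}\varphi G^2\Big)'=\omega\Big(|G'|^2-WG^2-\Big|G'-\frac{\varphi'}\varphi G\Big|^2\Big).
\]
The function $\omega\varphi'G^2/\varphi$ tends to $0$ at $r_0$. It is nonpositive on $(0,r_0)$ and nonnegative on $(r_0,\infty)$. Integrating over $(\varepsilon,1/\varepsilon)$ and letting $\varepsilon\rightarrow0$, we obtain \eqref{Hardy}. It remains to choose $\varphi$.

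For $k=2,3$, let $\eta=1/(r+2)$. A computation gives
\[
r\mathcal N(-\eta)=P(\eta):=1-4\eta+(7-k)\eta^2-4\eta^3 .
\]
Since $P(0)>0>P(\frac12)$, the polynomial $P$ has a zero $\eta_0\in(0,\frac12)$. We take $\varphi=\eta_0-\eta$. Then
\[
rW=\frac{P(\eta)-P(\eta_0)}{\eta_0-\eta}\geq\min_{\R}(-P')=4-\frac{(7-k)^2}{12},
\]
which equals $23/12$ for $k=2$ and $8/3$ for $k=3$.

For $4\leq k\leq6$, we take $r_0=\sqrt{k-2}$ and $\varphi=\log(r/r_0)$. Then $\mathcal N\varphi=1-r_0^2/r^2$, so that
\[
rW=2r_0\frac{\sinh\xi}\xi\geq2r_0,\qquad\xi:=\log\frac{r_0}r .
\]
The function $\log\frac{\sinh\xi}\xi-\frac\xi5$ is convex, and its derivative is negative at $0$ and positive at $1$. Hence its minimum is attained in $[0,1]$. On this interval it is at least
\[
\log\Big(1+\frac{\xi^2}6\Big)-\frac\xi5\geq\frac{11}{72}\xi^2-\frac\xi5\geq-\frac{18}{275}>-\frac15\log\sqrt2\geq-\frac15\log r_0 .
\]
Therefore $rW\geq2r_0r^{-1/5}$ as well.

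For $k\geq7$, we take $\varphi=1-(k-4)r^{-2}$. Then $W=2(k-4)r^{-2}\geq(k-1)r^{-2}$.
\end{proof}

For $2\leq k\leq6$, we fix the following constants:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
k&2&3&4&5&6\\\hline
c_k&3/4&3/(2\sqrt2)&3/2&2&12/5\\
\beta_k&1/2&1/2&2/5&2/5&2/5
\end{array}
\]
They satisfy
\begin{equation}\label{num1}
p+1\leq\sqrt2\cdot3^{\beta_k}c_k .
\end{equation}
Also, $\sqrt{2\pi}\,c_2<23/12$, $\sqrt{2\pi}\,c_3=\frac32\sqrt\pi<8/3$, and $\frac56c_k\leq\sqrt{k-2}$ for $k=4,5,6$. Hence Lemmas \ref{Lh} and \ref{LH} give
\begin{equation}\label{num2}
yW(y)\geq2c_k\,z^{\frac12-\beta_k}\,h(\sqrt z\,y)\qquad\text{for }y>0,\ 0<z<1,\ 2\leq k\leq6 .
\end{equation}
For $k\geq4$, we used here that $z^{1/10}\max\{1,(\sqrt z\,y)^{-1/5}\}\leq\max\{1,y^{-1/5}\}$.

\begin{lemma}\label{Lconv}
Let $2\leq k\leq6$, and let $\Theta\in C^2[0,2]$ be nonnegative, nonincreasing and convex. Then
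\begin{align}
\Theta(1)+2p\int_1^2v^{p-1}\sqrt{2-v}\,\Theta(v)\,dv&\leq\sqrt2\,c_k\int_0^2v^p\Theta(v)\,dv,\label{conv1}\\
\Theta(1)&\leq\sqrt2\,(3^{\beta_k}-1)c_k\int_0^2v^p\Theta(v)\,dv.\label{conv2}
\end{align}
\end{lemma}

\begin{proof}
We use the following table, in which the decimals are truncated:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
k&2&3&4&5&6\\\hline
\delta_k&1/2&1&3/2&9/4&13/4\\
\sqrt2\,c_k2^{p+1}/(p+1)&2&3&4.8&7.54&10.97\\
\max_{0\leq\xi\leq1}(\xi+\delta_k\xi^2)(1+\xi)^{-p-2}&0.265&1/4&0.224&0.216&0.213\\
\sqrt2\,c_k/((p+1)(p+2))&0.282&1/4&0.242&0.235&0.215
\end{array}
\]
The maximum in the table is attained at the smaller of $1$ and the positive root of $p\delta_k\xi^2+(p+1-2\delta_k)\xi=1$.

On $[1,2]$, the function $pv^{p-1}\sqrt{2-v}$ is largest at $v=1$ if $k\leq4$, at $v=4/3$ if $k=5$, and at $v=3/2$ if $k=6$. In each case it is at most $\delta_k$. So \eqref{conv1} follows from
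\[
\Theta(1)+2\delta_k\int_1^2\Theta\,dv\leq\sqrt2\,c_k\int_0^2v^p\Theta\,dv .
\]
By Taylor's formula at $v=2$, $\Theta$ is a nonnegative superposition of the constant $1$ and of the functions $(v_0-v)_+$ with $0\leq v_0\leq2$. The case $v_0\leq1$ is trivial. For the constant, and for $v_0=1+\xi$, the inequality reads
\[
1+2\delta_k\leq\frac{\sqrt2\,c_k2^{p+1}}{p+1}\qquad\text{and}\qquad
\xi+\delta_k\xi^2\leq\frac{\sqrt2\,c_k(1+\xi)^{p+2}}{(p+1)(p+2)},
\]
respectively. Both hold by the table.

The measure $v^pdv$ on $[0,\frac{p+2}{p+1}]$ has barycenter $1$. By Jensen's inequality,
\[
\Theta(1)\leq\sqrt2\,d_k\int_0^2v^p\Theta\,dv,\qquad d_k:=\frac{p+1}{\sqrt2}\Big(\frac{p+1}{p+2}\Big)^{p+1}.
\]
For $k=2,\dots,6$, the number $d_k$ is less than $0.50$, $0.63$, $0.77$, $0.90$, $1.03$, respectively. Since $3^{1/2}>1.73$ and $3^{2/5}>1.55$, we get $d_k\leq(3^{\beta_k}-1)c_k$. This proves \eqref{conv2}.
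\end{proof}

\subsection{Spherical harmonics decomposition in Gauss space}

Let $d\geq2$ and let $L_j=L_j^{(d/2-1)}(s)$ be the Laguerre polynomials; see \cite[Chapter V]{Sze75}. Every radial $V\in L^2(\gamma_d)$ has an orthogonal expansion
\[
V=\sum_{j=0}^\infty[V]_jL_j,\qquad\Pi_{2j}V=[V]_jL_j .
\]
We need the Gaussian forms of the two changes of dimension used in \cite{DLL25}.

First, every $g\in L^2(\gamma_k)$ is an orthogonal sum of terms $YV$. Here $V$ is radial, and $Y$ runs over an orthonormal basis of the harmonic polynomials in $L^2(\gamma_k)$, consisting of homogeneous ones. This decomposition is preserved by the Hermite projections and by multiplication by radial functions. If $Y$ has degree $\ell$, then $YL_j^{(k/2+\ell-1)}(s)$ lies in the range of $\Pi_{\ell+2j}$. Therefore, for bounded radial $F$,
\begin{equation}\label{lift1}
\int_{\R^k}F\,|YV|^2d\gamma_k=\int_{\R^{k+2\ell}}FV^2d\gamma_{k+2\ell},\qquad
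\Vert\Pi_{\ell+2j}(YV)\Vert_{L^2(\gamma_k)}=\Vert\Pi_{2j}V\Vert_{L^2(\gamma_{k+2\ell})},
\end{equation}
and the other Hermite components of $YV$ vanish.

Second, let $G\in H^1(\gamma_k)$ be radial and let $V=G'/r=\partial_sG$. Recall that $\partial_sL_j^{(a)}=-L_{j-1}^{(a+1)}$ and $\Vert\nabla\Pi_{2j}G\Vert^2=2j\Vert\Pi_{2j}G\Vert^2$. Hence, for $j\geq1$,
\begin{equation}\label{lift2}
\int_{\R^k}F\,|\nabla G|^2d\gamma_k=k\int_{\R^{k+2}}FV^2d\gamma_{k+2},\qquad
k\Vert\Pi_{2j-2}V\Vert_{L^2(\gamma_{k+2})}^2=2j\Vert\Pi_{2j}G\Vert_{L^2(\gamma_k)}^2 .
\end{equation}

The generating function of the Laguerre polynomials is $\sum_j\xi^jL_j=(1-\xi)^{-d/2}e^{-s\xi/(1-\xi)}$. It shows that, in dimension $d$ and for $\tau>0$,
\begin{equation}\label{coef}
[e^{-\tau s}]_j=t^j(1-t)^{d/2},\qquad t=\frac\tau{1+\tau}.
\end{equation}
The next lemma is a Schur test. The positivity on which it rests is classical in the theory of birth and death processes \cite{KM58}.

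\begin{lemma}\label{LS}
Let $F$ be an average of functions $e^{-\tau s}$, $\tau>0$, with respect to a probability measure. Let $w\in L^2(\gamma_d)$ be radial, with $[w]_j>0$ for all $j$. Then, for all radial $V\in L^2(\gamma_d)$,
\[
\int_{\R^d}FV^2d\gamma_d\leq\sum_{j=0}^\infty\frac{[Fw]_j}{[w]_j}\Vert\Pi_{2j}V\Vert^2 .
\]
\end{lemma}

\begin{proof}
With $t$ as in \eqref{coef}, the generating function gives, for small $\xi$ and $\eta$,
\[
\sum_{i,j}\xi^i\eta^j\int_{\R^d}e^{-\tau s}L_iL_j\,d\gamma_d=(1-t)^{d/2}\big[(1-t\xi)(1-t\eta)-(1-t)^2\xi\eta\big]^{-d/2}.
\]
Factoring out $(1-t\xi)(1-t\eta)$ and using the binomial series, we see that all Taylor coefficients are nonnegative. Thus $K_{ij}:=\int FL_iL_j\,d\gamma_d\geq0$, and
\[
\int_{\R^d}FV^2d\gamma_d\leq\sum_{i,j}K_{ij}\,\big|[V]_i[V]_j\big|\leq\sum_j\frac{[V]_j^2}{[w]_j}\sum_iK_{ij}[w]_i .
\]
The inner sum equals $\int FwL_j\,d\gamma_d=[Fw]_j\Vert L_j\Vert^2$.
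\end{proof}

\subsection{A localization principle for odd maps}

Given a sequence $m_0\geq m_1\geq\dots\geq0$, we define, in every dimension,
\begin{equation}\label{defQ}
\M:=\sum_{d=0}^\infty m_{\lfloor d/2\rfloor}\Pi_d,\qquad Q(f):=\langle f,\M f\rangle .
\end{equation}
Note that $Q(f(U\cdot))=Q(f)$ for every matrix $U$ with orthonormal rows.

\begin{theorem}\label{Loc}
Let $\phi\in L^2(\gamma_k)$ be radial and let $C\geq0$. Assume that
\[
Q(g)\leq C\qquad\text{for all }g:\R^k\rightarrow\B^k\text{ with }\int_{\R^k}g\,\phi\,d\gamma_k=0 .
\]
Then $Q(f)\leq C$ for all $N\geq k$ and all odd $f:\R^N\rightarrow\B^k$.
\end{theorem}

\begin{proof}
Suppose that $f$ is odd and $Q(f)>C$. Replacing $f$ by $T_\theta f$ with $\theta$ close to $1$, we may assume that $f$ is smooth and that each of its derivatives is bounded. We will find a map $g(y)=f(a+Sy)$, $y\in\R^k$, that violates the assumption.

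\textbf{Step 1: the affine images of $f$.} Let $n=(k+1)N$, and fix $\varepsilon>0$ such that $q_0:=Q(f)-\varepsilon N>C$. For $a\in\R^N$ and $A\in\R^{N\times n}$, set
\[
q(a,A):=Q\big(f(a+A\,\cdot)\big)-\varepsilon\big(|a|^2+|A|^2\big),
\]
where $|A|$ is the Hilbert--Schmidt norm. The function $q$ is smooth and even, its superlevel sets are compact, and $q(0,0)=0$. For $\vartheta\in\Sp^k$, the matrix $A_\vartheta:=(\vartheta_0I_N\ \cdots\ \vartheta_kI_N)$ has orthonormal rows. Hence $q(0,A_\vartheta)=q_0$.

Let $e\in\R^n$ be a unit vector and let $A(t):=A(I_n+tee^T)$. We claim that
\begin{equation}\label{trans}
\frac{d^2}{dt^2}\Big|_{t=0}q(a+tAe,A)\geq\frac d{dt}\Big|_{t=0}q(a,A(t)).
\end{equation}
The term with $\varepsilon$ contributes $-2\varepsilon|Ae|^2$ to both sides. Let $u(x)=f(a+Ax)$. The adjoint of $\partial_e$ in $L^2(\gamma_n)$ is $x\cdot e-\partial_e$, and $\partial_e\Pi_{d+1}=\Pi_d\partial_e$. So half the difference of the two sides of \eqref{trans} equals
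\begin{align*}
\langle\partial_eu,\M\partial_eu\rangle+\langle\partial_e^2u-(x\cdot e)\partial_eu,\M u\rangle
&=\langle\partial_eu,\M\partial_eu\rangle-\langle\partial_eu,\partial_e\M u\rangle\\
&=\sum_{d=0}^\infty\big(m_{\lfloor d/2\rfloor}-m_{\lfloor(d+1)/2\rfloor}\big)\Vert\Pi_d\partial_eu\Vert^2\geq0 .
\end{align*}

\textbf{Step 2: a lower bound for the Morse index.} The critical values of $q$ in $[C,q_0]$ form a closed set, which has measure zero by Sard's theorem. Choose $C<q_1<q_2<q_0$ such that $[q_1,q_2]$ contains no critical value. Take a smooth function $\chi:(q_1,\infty)\rightarrow[0,\infty)$ that tends to $\infty$ at $q_1$, satisfies $\chi'<0$ on $(q_1,q_2)$, and vanishes on $[q_2,\infty)$. Let $\psi(A)$ be the sum of the squares of all minors of $A$ of order $k+1$. Then $\psi(A)=0$ if and only if $\operatorname{rank}A\leq k$. On $\Omega:=\{q>q_1\}$, define
\[
J(a,A):=\psi(A)+\chi(q(a,A)).
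\]
The function $J$ is smooth, even and nonnegative, and its sublevel sets are compact. Also, $(0,0)\notin\Omega$.

Let $(a,A)$ be a critical point of $J$ with $J(a,A)>0$. If $\psi(A)=0$, then $\nabla\psi(A)=0$ and $q_1<q(a,A)<q_2$. This gives $\nabla J=\chi'(q)\nabla q\neq0$, which is impossible. So $\operatorname{rank}A\geq k+1$.

Let $e$ be a unit vector with $Ae\neq0$. By the Cauchy--Binet formula, $\psi(A)$ depends only on $AA^T$, so we may compute it in an orthonormal basis of $\R^n$ containing $e$. Then $\frac d{dt}|_{t=0}\psi(A(t))$ is twice the sum of the squares of the minors that involve the column $Ae$. This is positive, because $Ae$ belongs to a set of $k+1$ independent columns. Since $\frac d{dt}|_{t=0}J(a,A(t))=0$, we obtain
\[
\chi'(q(a,A))<0\qquad\text{and}\qquad\frac d{dt}\Big|_{t=0}q(a,A(t))>0 .
\]
Now $\nabla_aJ=0$ implies $\nabla_aq=0$, and \eqref{trans} yields
\[
\frac{d^2}{dt^2}\Big|_{t=0}J(a+tAe,A)=\chi'(q(a,A))\,\frac{d^2}{dt^2}\Big|_{t=0}q(a+tAe,A)<0 .
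\]
Thus the Hessian of $J$ is negative definite on $(\operatorname{range}A)\times\{0\}$. It therefore has at least $k+1$ negative eigenvalues.

\textbf{Step 3: deformation.} We regard $J$ as a function on the manifold $\Omega/\{\pm1\}$. Let $0<\delta<L$ be regular values of $J$, with $L>\max_\vartheta J(0,A_\vartheta)$. By a $C^2$-small perturbation in the interior of the compact set $\{\delta\leq J\leq L\}$, we can make $J$ a Morse function on this set without changing $\{J\leq\delta\}$ or $\{J\leq L\}$. The new critical points are close to the old ones, so by Step 2 and compactness they all have index at least $k+1$. By Morse theory \cite[\S3]{Mil63}, $\{J\leq L\}$ is obtained from $\{J\leq\delta\}$, up to homotopy equivalence, by attaching cells of dimension at least $k+1$.

The odd map $\vartheta\mapsto(0,A_\vartheta)$ induces a map from the $k$-dimensional complex $\R P^k$ into $\{J\leq L\}$. By cellular approximation, it is homotopic to a map into $\{J\leq\delta\}$. We lift the homotopy to a map $\Sp^k\times[0,1]\rightarrow\Omega$ that starts at $(0,A_\vartheta)$. By uniqueness of lifts, it is odd in $\vartheta$ at all times. Hence, for arbitrarily small $\delta>0$, there is a continuous odd map
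\[
\Gamma_\delta:\Sp^k\rightarrow\{(a,A)\in\Omega:J(a,A)\leq\delta\}.
\]

\textbf{Step 4: the constraint.} If $\operatorname{rank}A\leq k$, write $A=SU$, where $S\in\R^{N\times k}$ and $U\in\R^{k\times n}$ has orthonormal rows. Set
\[
\Phi(a,A):=\int_{\R^k}f(a+Sy)\,\phi(y)\,d\gamma_k(y)\in\R^k .
\]
Since $SS^T=AA^T$, the matrix $S$ is determined up to right multiplication by an orthogonal matrix. As $\phi$ is radial, $\Phi$ is well defined. It is odd. It is also continuous, because along a convergent sequence of matrices $A$ the factors $S$ and $U$ have convergent subsequences. We extend $\Phi$ from the closed set $\{\operatorname{rank}A\leq k\}$ to all $(a,A)$ by Tietze's theorem, and we replace the extension by its odd part.

By the Borsuk--Ulam theorem, $\Phi\circ\Gamma_\delta$ has a zero. Letting $\delta\rightarrow0$ and using compactness, we find $(a,A)\in\Omega$ with $J(a,A)=0$ and $\Phi(a,A)=0$. Then $\operatorname{rank}A\leq k$ and $q(a,A)\geq q_2$. So $g(y)=f(a+Sy)$ satisfies $\int g\phi\,d\gamma_k=0$ and $Q(g)\geq q_2>C$, a contradiction.
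\end{proof}

\subsection{Proofs of Theorem \ref{T4} and Theorem \ref{T5}}

\begin{proof}[Proof of Theorem \ref{T4}]
Both assertions are proved in \cite{HNPTW} under the hypothesis that \eqref{VB} holds. They are parts (1) and (2) of the main theorem stated in the introduction of that paper; for the second one, see also \cite[Theorem 11.3]{HNPTW}. Theorem \ref{T1} verifies the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T5}]
Let $f(x)=\big(\cos(\pi\mu(x_1)),\sin(\pi\mu(x_1))\big)$. Since $\mu(x_1)$ is uniformly distributed on $(-1,1)$, the map $f$ has mean zero. It is also Lipschitz, so
\[
\frac{1-\Stab_\rho(f)}{1-\rho}=\sum_{d=1}^\infty\frac{1-\rho^d}{1-\rho}\Vert\Pi_df\Vert^2\leq\Vert\nabla f\Vert^2<\infty .
\]
As $\rho\rightarrow1$, the same quotient for $\fo$ increases to $\sum_dd\,\Vert\Pi_d\fo\Vert^2$. This sum is infinite because $x/|x|\notin H^1(\gamma_2)$. Hence $\Stab_\rho(f)>F_2(\rho)$ for $\rho$ close to $1$.
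\end{proof}

\section{The vector-valued Borell inequality -- Proofs of Theorem \ref{T3}, Theorem \ref{T2} and Theorem \ref{T1}}

For $\sigma>0$, let $z=\sigma/(1+\sigma)$ and
\[
P_j:=\int_0^zt^{j-\frac12}(1-t)^pdt,\qquad R_j:=\int_z^1t^{j-\frac12}(1-t)^pdt .
\]
We define
\[
m_j(\sigma):=\frac{P_j}{P_j+R_j}=I_z\Big(j+\frac12,\frac{k+1}2\Big),\qquad\mu_\sigma(x):=\mu(\sqrt\sigma\,r).
\]
Recall that $I_z(a,b)$ is decreasing in $a$ and increasing in $b$. In particular, $m_j(\sigma)$ decreases in $j$. Let $\M_\sigma$ and $Q_\sigma$ be given by \eqref{defQ} for this sequence, and let
\[
D_\sigma(f):=Q_\sigma(\fo)-Q_\sigma(f)
\]
be the corresponding deficit. If $\nu$ is a finite nonnegative measure on $(0,\infty)$, then $\mu_\nu$, $Q_\nu$ and $D_\nu$ denote the integrals of $\mu_\sigma$, $Q_\sigma$ and $D_\sigma$ with respect to $d\nu(\sigma)$.

We first show that only the radial mode has to be examined.

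\begin{lemma}\label{L1}
Let $2\leq k\leq N$. Then $Q_\nu(\fo)=\int_{\R^k}\mu_\nu\,d\gamma_k$. Assume that there is a radial $\phi\in L^2(\gamma_k)$ such that
\begin{equation}\label{rad}
Q_\nu(g)\leq\int_{\R^k}\mu_\nu\,|g|^2d\gamma_k
\end{equation}
for all real radial $g\in L^2(\gamma_k)$ with $\langle g,\phi\rangle=0$. Then $D_\nu(f)\geq0$ for all odd $f:\R^N\rightarrow\B^k$.
\end{lemma}

\begin{proof}
Let $\ell\geq1$ and $d=k+2\ell$. Then $1/r\in L^2(\gamma_d)$, and
\[
\frac1r=\frac1{\sqrt{2\pi}}\int_0^\infty e^{-\tau s}\frac{d\tau}{\sqrt\tau},\qquad
\frac{\mu_\sigma}r=\frac1{\sqrt{2\pi}}\int_0^\sigma e^{-\tau s}\frac{d\tau}{\sqrt\tau}.
\]
By \eqref{coef}, $[e^{-\tau s}]_j\,\tau^{-1/2}d\tau=t^{j-\frac12}(1-t)^{\frac{d-3}2}dt$. Therefore $[1/r]_j>0$ and
\begin{equation}\label{ewald}
[\mu_\sigma/r]_j=I_z\Big(j+\frac12,\frac{d-1}2\Big)\,[1/r]_j .
\end{equation}
On $\R^k$, the components of $\fo$ are $x_i\cdot\frac1r$. So the case $\ell=1$ of \eqref{ewald} says that $\M_\sigma\fo=\mu_\sigma\fo$. This gives the first assertion.

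By Craig's formula \cite{Cra91},
\[
1-\mu_\sigma=\frac2\pi\int_0^{\pi/2}e^{-\sigma s/\sin^2\theta}d\theta .
\]
We can therefore apply Lemma \ref{LS} with $F=1-\mu_\sigma$ and $w=1/r$. Together with \eqref{ewald}, it gives, for radial $V\in L^2(\gamma_d)$,
\[
\int_{\R^d}\mu_\sigma V^2d\gamma_d\geq\sum_{j=0}^\infty I_z\Big(j+\frac12,\frac{d-1}2\Big)\Vert\Pi_{2j}V\Vert^2\geq\sum_{j=0}^\infty m_{j+\lfloor\ell/2\rfloor}(\sigma)\Vert\Pi_{2j}V\Vert^2 .
\]
We integrate with respect to $\nu$ and use \eqref{lift1}. This shows that \eqref{rad} holds for every $g=YV$ with $\deg Y\geq1$.

Now let $g:\R^k\rightarrow\B^k$ satisfy $\int g\phi\,d\gamma_k=0$. The radial part of each component of $g$ is orthogonal to $\phi$. Summing \eqref{rad} over the components and the modes, we get
\[
Q_\nu(g)\leq\int_{\R^k}\mu_\nu|g|^2d\gamma_k\leq\int_{\R^k}\mu_\nu\,d\gamma_k=Q_\nu(\fo).
\]
Theorem \ref{Loc} completes the proof.
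\end{proof}

The function $\phi$ will be supplied by the following duality argument.

\begin{lemma}\label{L2}
Let $\M$ and $Q$ be as in \eqref{defQ}, where $0<m_j\leq1$ and $m_j$ decays exponentially. Let $\lambda$ be radial, with $0<\lambda\leq1$ a.e., and let $r_1>0$. Assume that
\begin{equation}\label{dual}
\int_{\R^k}\Big(\frac1\lambda-1\Big)G^2d\gamma_k\leq\sum_{j=0}^\infty\Big(\frac1{m_j}-1\Big)\Vert\Pi_{2j}G\Vert^2
\end{equation}
for all smooth radial $G\in H^1(\gamma_k)$ with $G(r_1)=0$. Then there is a radial $\phi\in L^2(\gamma_k)$ such that $Q(g)\leq\int\lambda g^2d\gamma_k$ for all radial $g\in L^2(\gamma_k)$ with $\langle g,\phi\rangle=0$.
\end{lemma}

\begin{proof}
For some $\theta<1$, we can write $\M=T_\theta\M'$ with $\M'$ bounded. So $G:=\M g$ is smooth and belongs to $H^1(\gamma_k)$, and $g\mapsto G(r_1)$ is a bounded functional on the radial subspace of $L^2(\gamma_k)$. Let $\phi$ represent it. If $\langle g,\phi\rangle=0$, then adding $\Vert G\Vert^2$ to both sides of \eqref{dual} gives $\int\lambda^{-1}G^2d\gamma_k\leq Q(g)$. Hence
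\[
Q(g)^2=\langle g,G\rangle^2\leq\int_{\R^k}\lambda g^2d\gamma_k\int_{\R^k}\lambda^{-1}G^2d\gamma_k\leq Q(g)\int_{\R^k}\lambda g^2d\gamma_k .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $Z$ and $X$ be independent standard Gaussian variables in $\R$ and $\R^k$. By Lemma \ref{L1},
\[
Q_\sigma(\fo)=\mathbb{P}\big(Z^2\leq\sigma|X|^2\big)=\mathbb{P}\Big(\frac{Z^2}{Z^2+|X|^2}\leq z\Big)=I_z\Big(\frac12,\frac k2\Big).
\]
So we have to show that $D_\sigma(f)\geq0$. Let $r_0$ and $W$ be as in Lemma \ref{LH}. By Lemma \ref{L1}, with $\nu$ the Dirac mass at $\sigma$, and Lemma \ref{L2}, it suffices to prove that
\begin{equation}\label{goal}
\int_{\R^k}\Big(\frac1{\mu_\sigma}-1\Big)G^2d\gamma_k\leq\frac{z^{\beta_k}}{2c_k\sigma}\int_{\R^k}e^{-\sigma s}|\nabla G|^2d\gamma_k\leq\sum_{j=1}^\infty\frac{R_j}{P_j}\Vert\Pi_{2j}G\Vert^2
\end{equation}
for all smooth radial $G\in H^1(\gamma_k)$ with $G(r_0/\sqrt{1+\sigma})=0$.

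Put $y=\sqrt{1+\sigma}\,r$, so that $\sqrt\sigma\,r=\sqrt z\,y$. By \eqref{num2},
\[
\frac1{\mu_\sigma}-1=e^{-\sigma s}\,\frac{h(\sqrt z\,y)}{\sqrt z\,y}\leq\frac{z^{\beta_k}}{2c_k\sigma}\,e^{-\sigma s}(1+\sigma)W(y).
\]
Thus the first inequality in \eqref{goal} follows from \eqref{Hardy} with $b=1+\sigma$.

To prove the second one, we pass to $V=G'/r$ on $\R^{k+2}$. In the rest of the proof, all Laguerre coefficients are taken in dimension $d=k+2$, for which $d/2=p+\frac32$. Let
\[
w:=\sigma^{3/2}e^{-\sigma s}+p\int_0^\sigma\frac{\tau^{3/2}}{1+\tau}\,e^{-\tau s}d\tau .
\]
For $j\geq1$, formula \eqref{coef} and an integration by parts give
\[
[w]_{j-1}=z^{j+\frac12}(1-z)^p+p\int_0^zt^{j+\frac12}(1-t)^{p-1}dt=\Big(j+\frac12\Big)P_j .
\]
By \eqref{lift2} and Lemma \ref{LS},
\[
\int_{\R^k}e^{-\sigma s}|\nabla G|^2d\gamma_k\leq\sum_{j=1}^\infty2j\,\frac{[e^{-\sigma s}w]_{j-1}}{[w]_{j-1}}\Vert\Pi_{2j}G\Vert^2\leq2\sum_{j=1}^\infty\frac{[e^{-\sigma s}w]_{j-1}}{P_j}\Vert\Pi_{2j}G\Vert^2 .
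\]
It remains to show that
\begin{equation}\label{key}
[e^{-\sigma s}w]_{j-1}\leq c_kz^{-\beta_k}\sigma R_j\qquad\text{for all }j\geq1 .
\end{equation}

Fix $j$ and let $\alpha=j+p+\frac12$. With $t=\tau/(1+\tau)$, we have
\[
[e^{-\tau s}]_{j-1}=t^\alpha\tau^{-p-\frac32},\qquad R_j=\int_\sigma^\infty t^{\alpha+1}\tau^{-p-2}d\tau ,
\]
and
\[
e^{-\sigma s}w=\sigma^{3/2}e^{-2\sigma s}+p\int_\sigma^{2\sigma}\zeta\,t\,\sqrt{\tau-\sigma}\,e^{-\tau s}d\tau .
\]
Here, for $\sigma\leq\tau\leq2\sigma$,
\begin{equation}\label{zeta}
\zeta:=\frac{\tau-\sigma}{t\,(1+\tau-\sigma)}=1-\frac\sigma{\tau(1+\tau-\sigma)}\leq1-\frac1{2(1+\sigma)} .
\end{equation}
We substitute $\tau=2\sigma/v$. Then $t=t(v)=2\sigma/(2\sigma+v)$, and the function $\Theta(v):=t(v)^{\alpha+1}$ is positive, decreasing and convex. We obtain
\begin{align*}
\mathcal I:=2^{p+\frac32}\sigma^p\,[e^{-\sigma s}w]_{j-1}&=t(1)^\alpha+2p\int_1^2\zeta\,v^{p-1}\sqrt{2-v}\,\Theta(v)\,dv,\\
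2^{p+\frac32}\sigma^{p+1}R_j&=\sqrt2\int_0^2v^p\Theta(v)\,dv .
\end{align*}
Since $1/z=1+1/\sigma$, inequality \eqref{key} becomes
\begin{equation}\label{key2}
\mathcal I\leq\sqrt2\,c_k\Big(1+\frac1\sigma\Big)^{\beta_k}\int_0^2v^p\Theta(v)\,dv .
\end{equation}

\textbf{Case 1:} $\sigma\geq\frac12$. We have $t(1)^\alpha=(1+\frac1{2\sigma})\Theta(1)$ and $\zeta\leq1$. By Lemma \ref{Lconv},
\[
\mathcal I\leq\sqrt2\,c_k\Big(1+\frac{3^{\beta_k}-1}{2\sigma}\Big)\int_0^2v^p\Theta(v)\,dv .
\]
The concave function $\xi\mapsto(1+\xi)^{\beta_k}$ lies above its chord on $[0,2]$. Taking $\xi=1/\sigma$, we get \eqref{key2}.

\textbf{Case 2:} $\sigma<\frac12$. Since $(vt(v))'=t(v)^2$ and $\alpha-p-1>0$,
\[
\int_0^1v^p\Theta(v)\,dv\geq t(1)^{\alpha-p-1}\int_0^1\big(vt(v)\big)^pt(v)^2dv=\frac{t(1)^\alpha}{p+1}.
\]
By \eqref{zeta}, $\zeta\leq\frac23$. As $p\leq3$, it follows that $2p\,\zeta\,v^{p-1}\sqrt{2-v}\leq(p+1)v^p$ on $[1,2]$. Therefore
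\[
\mathcal I\leq(p+1)\int_0^2v^p\Theta(v)\,dv .
\]
Since $1+1/\sigma>3$, \eqref{key2} follows from \eqref{num1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\kappa=\rho^2/(1-\rho^2)$ and consider the probability measure
\[
d\nu_\rho(\sigma):=\frac p\kappa\Big(1-\frac\sigma\kappa\Big)^{p-1}d\sigma\qquad\text{on }(0,\kappa).
\]
Then $\nu_\rho((\tau,\infty))=(1-\tau/\kappa)_+^p$. For $t=\tau/(1+\tau)$, we have $(1-t)(1-\tau/\kappa)=1-t/\rho^2$. By Fubini's theorem,
\[
\int P_j\,d\nu_\rho(\sigma)=\int_0^{\rho^2}t^{j-\frac12}\Big(1-\frac t{\rho^2}\Big)^pdt=\rho^{2j+1}\int_0^1t^{j-\frac12}(1-t)^pdt .
\]
That is, $\int m_j(\sigma)\,d\nu_\rho(\sigma)=\rho^{2j+1}$. Consequently, for odd $f$,
\begin{equation}\label{mix}
F_k(\rho)-\Stab_\rho(f)=D_{\nu_\rho}(f)=\int D_\sigma(f)\,d\nu_\rho(\sigma).
\end{equation}
We will show that this quantity is nonnegative, and that it vanishes only if
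\begin{equation}\label{level1}
\Vert\Pi_1f\Vert=\Vert\Pi_1\fo\Vert .
\end{equation}

\textbf{Case 1:} $2\leq k\leq6$. By Theorem \ref{T3}, the integrand in \eqref{mix} is nonnegative. If the integral vanishes, then $D_\sigma(f)=0$ for a.e. $\sigma\in(0,\kappa)$. As $\sigma\rightarrow0$, we have $m_j(\sigma)\leq m_1(\sigma)=o(m_0(\sigma))$ for $j\geq1$. Dividing by $m_0(\sigma)$ and letting $\sigma\rightarrow0$, we get \eqref{level1}.

\textbf{Case 2:} $k\geq7$, that is, $p\geq3$. Let $\lambda_\rho:=\mu_{\nu_\rho}$. Since $\mu_\sigma=\mathbb{P}(Z^2\leq\sigma r^2)$, we have $\lambda_\rho=\Lambda(\sqrt\kappa\,r)$, where
\[
\Lambda(y):=\mathbb{E}\Big(1-\frac{Z^2}{y^2}\Big)_+^p=\sqrt{\frac2\pi}\int_0^1(1-v^2)^p\,y\,e^{-y^2v^2/2}dv .
\]
The function $\Lambda$ increases from $0$ to $1$. Let $\mathcal L=\partial_y^2+(\frac{2p}y+y)\partial_y-\frac{2p}{y^2}$. Direct computations give
\begin{gather*}
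\mathcal L\Lambda=\sqrt{\frac2\pi}\,y\int_0^1\partial_v\Big(v(1-v^2)^{p+1}e^{-y^2v^2/2}\Big)dv=0,\\
\mathcal L\Big(\frac{y^2}{y^2+p}\Big)=\frac{2p\big((p-3)y^2+p(p+1)\big)}{(y^2+p)^3}\geq0 .
\end{gather*}
Hence $\frac{y^2}{y^2+p}-\Lambda$ has no positive maximum. It tends to $0$ at $0$ and at $\infty$, so it is nonpositive. This means that $\frac1{\lambda_\rho}-1\leq\frac{k-1}{2\kappa r^2}$. If $G\in H^1(\gamma_k)$ is smooth and radial with $G(r_0)=0$, then Lemma \ref{LH} and Bernoulli's inequality yield
\[
\int_{\R^k}\Big(\frac1{\lambda_\rho}-1\Big)G^2d\gamma_k\leq\frac{\Vert\nabla G\Vert^2}{2\kappa}=\sum_{j=0}^\infty j(\rho^{-2}-1)\Vert\Pi_{2j}G\Vert^2\leq\sum_{j=0}^\infty(\rho^{-2j}-1)\Vert\Pi_{2j}G\Vert^2 .
\]
By Lemma \ref{L2} with $m_j=\rho^{2j}$, there is a radial $\phi$ such that
\begin{equation}\label{seven}
Q_{\nu_\rho}(g)=\sum_{j=0}^\infty\rho^{2j+1}\Vert\Pi_{2j}g\Vert^2\leq\rho\int_{\R^k}\lambda_\rho\,g^2d\gamma_k
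\end{equation}
for all radial $g$ orthogonal to $\phi$. Lemma \ref{L1} now gives $D_{\nu_\rho}(f)\geq0$, for every $\rho\in(0,1)$.

To treat equality, we use the spare factor $\rho$ in \eqref{seven}. Let $0<\rho'<\rho$, $\kappa'=\rho'^2/(1-\rho'^2)$ and $\varepsilon=\min\{\kappa'/\kappa,1-\rho\}$. Then $\nu:=\nu_\rho-\varepsilon\nu_{\rho'}$ is a nonnegative measure. We have $Q_\nu\leq Q_{\nu_\rho}$, and $\mu_\nu\geq\rho\lambda_\rho$ because $\lambda_{\rho'}\leq\lambda_\rho$. So \eqref{seven} implies \eqref{rad} for $\nu$, and Lemma \ref{L1} gives
\[
D_{\nu_\rho}(f)\geq\varepsilon D_{\nu_{\rho'}}(f)\geq0 .
\]
If $D_{\nu_\rho}(f)=0$, then $\Stab_{\rho'}(f)=F_k(\rho')$ for all $\rho'<\rho$. Dividing by $\rho'$ and letting $\rho'\rightarrow0$, we get \eqref{level1}.

It remains to deduce from \eqref{level1} that $f\in E_{N,k}$. Write $\Pi_1f=Ax$, and let $a_1,\dots,a_k$ be the eigenvalues of $AA^T$. Their sum is $|A|^2=\Vert\Pi_1f\Vert^2>0$. The function $(a_i)\mapsto\mathbb{E}(\sum_ia_iX_i^2)^{1/2}$ is symmetric, and it is strictly concave on the simplex $\{a_i\geq0,\ \sum_ia_i=|A|^2\}$. Hence
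\[
|A|^2=\int_{\R^N}f\cdot Ax\,d\gamma_N\leq\int_{\R^N}|Ax|\,d\gamma_N=\mathbb{E}\Big(\sum_{i=1}^ka_iX_i^2\Big)^{1/2}\leq\frac{|A|}{\sqrt k}\,\mathbb{E}|X|=|A|\,\Vert\Pi_1\fo\Vert .
\]
By \eqref{level1}, both inequalities are equalities. The second one shows that $AA^T$ is a positive multiple of $I_k$. The first one then shows that $f=Ax/|Ax|$ a.e. Conversely, every element of $E_{N,k}$ has noise stability $F_k(\rho)$, by orthogonal invariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $f_e$ and $f_o$ be the even and odd parts of $f$. Since $\B^k$ is convex and symmetric, $f_o$ takes values in $\B^k$. By Theorem \ref{T2},
\[
\Stab_{-\rho}(f)=\Stab_\rho(f_e)-\Stab_\rho(f_o)\geq-\Stab_\rho(f_o)\geq-F_k(\rho).
\]
Equality holds if and only if $f_e=0$ a.e. and $f_o$ agrees a.e. with an element of $E_{N,k}$.
\end{proof}

\end{document}
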